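\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.9cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mc}{\mathcal}
\newcommand{\fk}{\mathfrak}
\newcommand{\W}{\mathcal{W}}
\newcommand{\La}{\Lambda}
\newcommand{\hLa}{\widehat{\Lambda}}
\newcommand{\mush}{\mu sh}
\newcommand{\muhom}{\mu hom}
\newcommand{\sHom}{\mathcal{H}om}
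\DeclareMathOperator{\rdim}{Rdim}
\DeclareMathOperator{\ddim}{Ddim}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\ads}{ads}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\id}{id}

\title[A sharp bound on the Rouquier dimension]{A sharp bound on the Rouquier dimension of wrapped Fukaya categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the wrapped Fukaya category of a stably polarized Weinstein pair of real dimension $2n$ has Rouquier dimension at most $n$. This bound is attained for every $n$. It was obtained by Bai and C\^ot\'e for $n\leq 3$, together with the bound $2n-3$ in higher dimensions. We also show that the diagonal dimension is at most $n+1$.

On the algebro-geometric side, it follows that Orlov's conjecture holds for every variety, of any dimension, which is homologically mirror to such a pair. On the symplectic side, we answer the polarized Weinstein case of a question of Hanlon, Hicks and Lazarev.
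\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}
The Rouquier dimension of a triangulated category \cite{Ro} counts the cones needed to build all objects from a single well-chosen one, when sums, shifts and summands are free. Bai and C\^ot\'e \cite{BC} began the systematic study of this invariant for the wrapped Fukaya category $\W(X,A)$ of a Weinstein pair. In this paper we determine its largest possible value among stably polarized pairs of a given dimension.

A \emph{stable polarization} of a symplectic manifold $X$ is an isomorphism between $TX\oplus\C^a$, for some $a\geq 0$, and the complexification of a real vector bundle. Any Lagrangian plane field provides one. Throughout, $\W(X,A)$ is defined over an arbitrary field $k$, with the grading and orientation data induced by the stable polarization.

\subsection{Upper bounds and Orlov's conjecture}

\subsubsection{Motivation}
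Upper bounds on the Rouquier dimension are of particular interest because of the following conjecture.

\begin{conjecture}[Orlov {\cite[Conj.\ 10]{Or}}]\label{conj:orlov}
A smooth quasi-projective scheme $Y$ satisfies $\rdim D^b\Coh(Y)=\dim Y$.
\end{conjecture}

Rouquier showed that the left hand side lies between $\dim Y$ and $2\dim Y$. Under mirror symmetry, the missing upper bound becomes the inequality
\begin{equation}\label{eq:goal}
\rdim \W(X,A)\leq n,\qquad \dim_\R X=2n.
\end{equation}
The following was known about \eqref{eq:goal}.
\begin{enumerate}
\item For polarizable pairs, Bai and C\^ot\'e \cite[Sec.\ 4]{BC} used arborealization to prove \eqref{eq:goal} when $n\leq 3$, and the bound $2n-3$ when $n\geq 4$.
\item The inequality holds for cotangent bundles, also in the presence of stops \cite{BC,FH,HHL1}. Favero and Huang \cite{FH} deduced Conjecture \ref{conj:orlov} for toric varieties in this way; see \cite{HHL2} for another proof.
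\item Hanlon, Hicks and Lazarev \cite[Sec.\ 1.1]{HHL1} proved that $\rdim\W(X)\leq n+1$ if $X$ is polarized by a Lagrangian distribution which is \emph{trivial} as a vector bundle.
\end{enumerate}
The last authors asked whether there are Liouville manifolds with $\rdim \W(X)>n$, and whether they can be taken Weinstein or polarized \cite[Sec.\ 1.2]{HHL1}.

\subsubsection{Results}
Our main result shows that they cannot be both.

\begin{theorem}[see Corollary \ref{cor:tame}]\label{thm:main}
Let $(X,A)$ be a stably polarized Weinstein pair of real dimension $2n$, where $A$ may be empty. Then
\[
\rdim\W(X,A)\leq n \qquad\text{and}\qquad \ddim \W(X,A)\leq n+1.
\]
\end{theorem}

Here $\ddim$ is the diagonal dimension (Definition \ref{def:dims}). The first bound is optimal for each $n$, because $\Perf\W(T^*T^n)\simeq\Perf k[x_1^{\pm1},\dots,x_n^{\pm1}]$ has Rouquier dimension $n$. As a consequence, the restriction on the dimension in \cite[Thm.\ 1.2]{BC} can be removed.

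\begin{theorem}\label{thm:orlov}
Let $Y$ be a reduced separated scheme of finite type over $k$, of dimension $n$. Suppose that $D^b\Coh(Y)\simeq\Perf\W(X,A)$ for a stably polarized Weinstein pair of real dimension $2n$. Then $\rdim D^b\Coh(Y)=n$.
\end{theorem}

Smooth and singular examples of arbitrary dimension are given in Section \ref{sec:applications}. We do not prove \eqref{eq:goal} for Weinstein manifolds which have no stable polarization; see Remark \ref{rem:limits}.

\subsubsection{Methods: Thom classes and sheaves on the line}
We do not use arborealization. Our starting point is the work of Ganatra--Pardon--Shende \cite{GPS3} and Nadler--Shende \cite{NS}. After the skeleton is thickened by a disk of some large dimension $N-n$, their results realize the wrapped Fukaya category by sheaves on a manifold of dimension $N+1$, which we may take to be $\R^N\times\R$. A triangulation of this space gives the bound $N+1$. We improve on this in two steps.

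First, we recover the $N-n$ dimensions lost by thickening. A morphism is determined by its product with the Thom class of the thickening, which has degree $N-n$. After a generic contact isotopy, the thickened skeleton projects to $\R^N$ with finite fibers. The Thom class can then be represented on an $n$-dimensional polyhedron $K\subset\R^N$. We deduce that every object is a summand of one which comes from a sheaf supported on $K\times\R$.

Second, the remaining factor $\R$ costs nothing. Over each open simplex of a suitable triangulation of $K$, our sheaves are representations of a quiver of type $A$, so they are sums of finitely many indecomposables, with multiplicities. The skeleta of $K$ therefore build each of them with $n$ cones.

The idea of importing bounds from a cotangent bundle by means of an embedding is due to Hanlon--Hicks--Lazarev \cite{HHL1}. The second step also has precedents. Dynkin quivers are used to save cones in \cite[Lem.\ 5.6]{El} and in \cite{BC}, and Guillermou--Viterbo--Zhang \cite{GVZ} resolve sheaves on $M\times\R$ in the direction of $M$ alone to approximate objects of the filtered Fukaya category of $T^*M$. The main new ingredient is the first step, which makes the codimension of the embedding irrelevant.

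\section{Category theory}

\subsection{Notation and conventions}
Categories are $k$-linear dg (equivalently, $A_\infty$) categories, and all functors, limits and colimits are derived. We write $\hom$ for morphism complexes and $\mc C^c$ for the subcategory of compact objects of a compactly generated category $\mc C$.

For a collection of objects $\mc I$, let $\langle\mc I\rangle_1$ be its closure under finite sums, shifts and summands. Inductively, $\langle \mc I\rangle_{d+1}$ consists of the summands of extensions of an object of $\langle\mc I\rangle_1$ and an object of $\langle \mc I\rangle_d$. Let $\ads(G)$ be the collection of arbitrary direct sums of shifts of an object $G$.

\subsection{The Rouquier dimension and the diagonal dimension}

\begin{definition}[\cite{Ro,BF}]\label{def:dims}
Let $\mc A$ be a small category. Its \emph{Rouquier dimension} $\rdim\mc A$ is the least $d$ such that $\Perf\mc A=\langle G\rangle_{d+1}$ for some $G\in\Perf\mc A$. Its \emph{diagonal dimension} $\ddim\mc A$ is the least $d$ such that the diagonal bimodule lies in $\langle P\otimes_k P'\rangle_{d+1}$ for a perfect left module $P$ and a perfect right module $P'$.
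\end{definition}

Both numbers are unchanged on passing to the opposite category. If $\mc C$ is compactly generated, then bimodules over $\mc C^c$ are the same as colimit-preserving endofunctors of $\mc C$ \cite{To}. The diagonal corresponds to the identity. The bimodules $P\otimes_kP'$ correspond to the functors $\hom(Q,-)\otimes_k Q'$ with $Q,Q'\in\mc C^c$.

\begin{lemma}[{\cite[Cor.\ 3.14]{Ro}}]\label{lem:compact}
If $G\in\mc C^c$, then $\mc C^c\cap\langle\ads(G)\rangle_d=\langle G\rangle_d$ for all $d$. \qed
\end{lemma}

\section{Wrapped Fukaya categories and microlocal sheaves}

\subsection{Constructible sheaves}
For a real analytic manifold $M$, let $\Sh(M)$ be the unbounded derived category of sheaves of $k$-vector spaces. Our reference is \cite{KS}; see \cite[Sec.\ 4]{GPS3} and \cite{NS} for the unbounded setting. If $Z$ is locally closed, $k_Z$ is the constant sheaf on $Z$ extended by zero, and $E_Z=E\otimes k_Z$. A complex is \emph{weakly constructible} with respect to a partition if its cohomology sheaves are locally constant on each part. No finiteness is required of the stalks.

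We call a set or map \emph{definable} if it is globally subanalytic. This includes all bounded subanalytic subsets of Euclidean space. We use the dimension theory of definable sets and the cell decomposition and triangulation theorems \cite[Chs.\ 3, 4, 8]{vdD}.

\begin{lemma}\label{lem:line}
Stratify $\R$ by finitely many points and the complementary intervals. Every weakly constructible complex is a direct sum of shifts of sheaves $k_I$, where each $I$ is an interval (possibly a point) which is a union of strata.
\end{lemma}

\begin{proof}
These complexes form the derived category of representations of the poset of strata \cite[Sec.\ 8.1]{KS}, \cite[Sec.\ 4]{GPS3}, which is a quiver of type $A$. Its path algebra is hereditary, so every complex is the sum of its shifted cohomology modules \cite[Sec.\ 1.6]{Kr}. It has finite representation type, so every module, of any dimension, is a sum of finite dimensional indecomposables \cite{RT}. By Gabriel's theorem, these are the $k_I$.
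\end{proof}

\subsection{Microlocal sheaves}
Let $\pi:S^*M\to M$ be the cosphere bundle. For a closed set $\hLa\subset S^*M$, let $\Sh_{\hLa}(M)$ consist of the sheaves whose microsupport at infinity lies in $\hLa$. It is closed under limits and colimits in $\Sh(M)$.

Microlocal sheaves form a sheaf of categories $\mush$ on $S^*M$. The sheaf of morphisms between the images of $E,E'\in\Sh(M)$ is $\muhom(E,E')$, which we always regard as a complex on $S^*M$. By \cite[Prop.\ 4.4.2]{KS}, there is a natural map
\begin{equation}\label{eq:mu}
\pi^{-1}\sHom(E,E')\longrightarrow\muhom(E,E').
\end{equation}
In particular, a morphism $f:E\to E'$ gives a section $\mu(f):k_{S^*M}\to\muhom(E,E')$.

\begin{fact}\label{fact:sheaves}
The following properties are standard.
\begin{enumerate}
\item\label{f:constr} If $\hLa$ is closed, subanalytic and isotropic, there is a subanalytic stratification of $M$ for which all objects of $\Sh_{\hLa}(M)$ are weakly constructible \cite[Cor.\ 8.3.22, Prop.\ 8.4.1]{KS}.
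\item\label{f:flow} Suppose that, in some open subset of $S^*M$, a contact Hamiltonian vanishes on the microsupports of $E$ and $E'$. Then $\muhom(E,E')$ is locally constant along its flow lines in that subset \cite[Cor.\ 6.4.3, Prop.\ 5.4.5]{KS}.
\item\label{f:embed} Let $i:M\to M'$ be a closed embedding and $\rho:T^*M'|_M\to T^*M$ the restriction of covectors. The microsupport of $i_*E$ is the preimage under $\rho$ of that of $E$. At the covectors where $\rho\neq0$, there is a natural isomorphism $\muhom(i_*E,i_*E')\simeq\rho^{-1}\muhom(E,E')$ \cite[Props.\ 5.4.4, 4.4.7]{KS}.
\item\label{f:gks} If $\phi$ is the time-one map of a contact isotopy of $S^*M$, there is an autoequivalence $\Psi$ of $\Sh(M)$ which moves microsupports at infinity by $\phi$ \cite[Thm.\ 3.7, Prop.\ 3.12]{GKS}. There is a natural isomorphism $\muhom(\Psi E,\Psi E')\simeq\phi_*\muhom(E,E')$ \cite[Thm.\ 7.2.1]{KS}.
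\end{enumerate}
\end{fact}

The isomorphisms in \eqref{f:embed} and \eqref{f:gks} are the maps induced by $i_*$ and $\Psi$ on morphism sheaves of $\mush$. They therefore identify $\mu(f)$ with $\mu(i_*f)$ and $\mu(\Psi f)$, respectively.

\subsection{Structural facts about wrapped Fukaya categories}
We say that a stopped Weinstein manifold $(X,\fk f)$ is \emph{tame} if $X$ is real analytic and stably polarized, and the relative skeleton $\fk c=\fk c_{X,\fk f}$ is subanalytic and isotropic. A stably polarized Weinstein pair $(X,A)$ can be deformed so that $(X,\fk c_A)$ is tame \cite[Cor.\ 7.28]{GPS3}, and $\W(X,A)\simeq\W(X,\fk c_A)$ by \cite[Cor.\ 3.9]{GPS2}. It is thus enough to consider tame stopped manifolds.

The only Floer-theoretic input to our bound is \cite[Thm.\ 1.4]{GPS3}. We need it together with the embedding and doubling constructions through which it is proved.

\begin{theorem}[Ganatra--Pardon--Shende, Nadler--Shende]\label{thm:gps}
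Let $(X,\fk f)$ be tame of dimension $2n$. There exist $r\geq0$, an analytic manifold $M$ of dimension $n+r+1$, a closed subanalytic isotropic set $\hLa\subset S^*M$, and an open subset $\La\subset\hLa$ with the following properties.
\begin{enumerate}
\item\label{g:embed} A Liouville domain with completion $X\times\C^r$ embeds as a Liouville hypersurface in $S^*M$, and $\La$ is the image of the part of $\fk c\times\R^r$ which lies in its interior.
\item\label{g:compare} The category $\mc C=\mush_\La(\La)$ is compactly generated, and $\mc C^c\simeq\Perf\W(X,\fk f)^{\mathrm{op}}$.
\item\label{g:double} The left and right orthogonal complements of the local systems in $\Sh_{\hLa}(M)$ coincide. Microlocalization along $\La$ restricts to an equivalence from this subcategory to $\mc C$.
\end{enumerate}
\end{theorem}

Items \eqref{g:embed} and \eqref{g:compare} are in \cite[Thm.\ 1.4, Sec.\ 7]{GPS3}, which builds on \cite{Sh}. The set $\hLa$ is the \emph{double} of $\La$: it consists of $\La$ and a small Reeb pushoff, joined along the boundary. Item \eqref{g:double} is the antimicrolocalization theorem of \cite[Sec.\ 7]{NS}, in the two-sided form used in \cite[Sec.\ 7]{GPS3}; see in particular \cite[Thm.\ 7.29]{NS}. That form multiplies $M$ by a circle and $\La$ by an interval, and we have absorbed these factors into $M$ and $r$.

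\subsection{Sheaf models}
The following definition records what we will use of Theorem \ref{thm:gps}. It remembers the number $n$ only through the degree of a cohomology class.

\begin{definition}\label{def:model}
Let $\mc C$ be a compactly generated category. A \emph{sheaf model of dimension $n$} for $\mc C$ consists of:
\begin{enumerate}
\item an analytic manifold $M$ of dimension $N+1$, where $N\geq n$, and a closed subanalytic isotropic set $\hLa\subset S^*M$;
\item a functor $w:\mc C\to\Sh_{\hLa}(M)$ which preserves limits and colimits;
\item an $\R$-constructible sheaf $L$ on $S^*M$, concentrated in degree zero, whose support is a compact subset of $\hLa$;
\item a class $\theta\in H^{N-n}(S^*M;L)$.
\end{enumerate}
We require that the map
\begin{equation}\label{eq:Theta}
\Theta:\hom_{\mc C}(F,G)\longrightarrow\Gamma\big(S^*M;L\otimes\muhom(wF,wG)\big)[N-n],\qquad f\longmapsto\theta\otimes\mu(wf),
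\end{equation}
has a left inverse as a natural transformation of functors of $(F,G)$.
\end{definition}

\begin{proposition}\label{prop:model}
The category $\mc C$ of Theorem \ref{thm:gps} has a sheaf model of dimension $n$.
\end{proposition}

\begin{proof}
Take $M$ and $\hLa$ from the theorem, so that $N-n=r$. Let $w$ be the inverse of the equivalence in Theorem \ref{thm:gps}\eqref{g:double}. Its image is both a left and a right orthogonal, so $w$ preserves colimits and limits. For $F,G\in\mc C$, put $\mc H=\muhom(wF,wG)|_\La$. Then $f\mapsto\mu(wf)$ is an isomorphism $\hom_{\mc C}(F,G)\simeq\Gamma(\La;\mc H)$.

Identify $\La$ with an open subset of $\fk c\times\R^r$. Choose a Liouville domain $X_0\subset X$ with completion $X$ and a number $\delta>0$, both small enough that $\La$ contains the compact set
\[
B_0=\fk c_0\times[-\delta,\delta]^r,\qquad \fk c_0=\fk c\cap X_0.
\]
Put $B_0'=\fk c_0\times\partial([-\delta,\delta]^r)$.

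Near the Liouville hypersurface, the contact form is $dt+\lambda$. The contact Hamiltonians $t$ and $\operatorname{Im}z_1,\dots,\operatorname{Im}z_r$ vanish on $\La$. Their flows restrict on $\La$ to the Liouville flow and to the translations of $\R^r$. By Fact \ref{fact:sheaves}\eqref{f:flow}, $\mc H$ is locally constant along these flows. Since $\La$ retracts onto $B_0$ along Liouville trajectories, we have $\Gamma(\La;\mc H)\simeq\Gamma(B_0;\mc H)$. Moreover $\mc H|_{B_0}$ is pulled back from $\fk c_0$; see \cite[Sec.\ 2.7]{KS} for both statements. Multiplication by the Thom class $\theta_0\in H^r(B_0,B_0';k)$ therefore gives a natural isomorphism
\begin{equation}\label{eq:thom}
\hom_{\mc C}(F,G)\simeq\Gamma(B_0;\mc H)\xrightarrow{\ \sim\ }\Gamma(B_0,B_0';\mc H)[r].
\end{equation}

It remains to enlarge $(B_0,B_0')$ to a subanalytic pair. By intersecting $\hLa$ with finite unions of small closed coordinate balls, we find compact subanalytic sets $B'\subset B\subset\La$ such that $B_0\subset B$, $B_0'\subset B'$, and $B'$ is disjoint from $\fk c\times\{0\}$. Let $L=k_{B\setminus B'}$. Let $\theta\in H^r(S^*M;L)=H^r(B,B';k)$ be the pullback of the generator of $H^r(\R^r,\R^r\setminus0;k)$. It restricts to $\theta_0$. Hence $\Theta$ followed by restriction to $(B_0,B_0')$ is the isomorphism \eqref{eq:thom}, and $\Theta$ has a natural left inverse.
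\end{proof}

\section{Upper bounds on the Rouquier dimension}\label{sec:bounds}

This section is devoted to the following result, which makes no reference to Fukaya categories.

\begin{theorem}\label{thm:model}
If $\mc C$ has a sheaf model of dimension $n$, then $\rdim\mc C^c\leq n$ and $\ddim\mc C^c\leq n+1$.
\end{theorem}

As motivation, consider local systems on a closed $n$-manifold, viewed as local systems on its tubular neighborhood in $\R^N$. A triangulation of the neighborhood has $N+1$ skeleta. By cellular approximation, however, the manifold can be pushed into the $n$-skeleton, so restriction to the $n$-skeleton loses no morphisms. For a singular skeleton, the thickened sheets overlap in the base and this argument is not available. Lemma \ref{lem:lift} below is a cohomological substitute which only needs the projection to have finite fibers.

\subsection{General position}
Write $p:\R^N\times\R\to\R^N$ for the projection.

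\begin{proposition}\label{prop:generic}
If $\mc C$ has a sheaf model of dimension $n$, then it has one in which $M=\R^N\times\R$ and the map $p\circ\pi:\supp L\to\R^N$ has finite fibers.
\end{proposition}

\begin{proof}
\emph{Step 1: passing to Euclidean space.} Choose a closed analytic embedding $i:M\to\R^m$ \cite{Gr}. Let $\nu$ be its conormal bundle, of rank $c$. We replace $w$ by $i_*w$, which still preserves limits and colimits. We replace $\hLa$ by the set of directions in $\rho^{-1}(0_M\cup\R_{>0}\hLa)$, with $\rho$ as in Fact \ref{fact:sheaves}\eqref{f:embed}. This set is closed, subanalytic and isotropic.

Use the Euclidean metric to split $T^*\R^m|_M=T^*M\oplus\nu$, and let
\[
U=\{\R_{>0}(\xi+\eta)\ :\ \xi\in T_x^*M,\ \eta\in\nu_x,\ x\in M,\ |\xi|=1,\ |\eta|<1\}\subset S^*\R^m.
\]
The map $q:U\to S^*M$ induced by $\rho$ is a bundle of open $c$-disks. Let $L'$ be the extension by zero of $q^{-1}L\otimes\mathrm{or}_\nu$, where $\mathrm{or}_\nu$ is the orientation local system. It is constructible, and its support is a compact subset of the new $\hLa$. For any complex $\mc H$ on $S^*M$, integration along the fibers of $q$ is an isomorphism
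\[
\Gamma_c(U;L'\otimes q^{-1}\mc H)[c]\simeq\Gamma(S^*M;L\otimes\mc H),
\]
natural in $\mc H$. Taking $\mc H=k$, we obtain from $\theta$ a class $\theta'\in H^{N+c-n}(S^*\R^m;L')$. Taking $\mc H=\muhom(wF,wG)$ and using Fact \ref{fact:sheaves}\eqref{f:embed}, we see that the map \eqref{eq:Theta} for $(i_*w,L',\theta')$ is identified with the one for $(w,L,\theta)$. Since $m=N+c+1$, the new model again has dimension $n$. We may thus assume that $M=\R^{N+1}$.

\emph{Step 2: making the front projection finite.} Write $S^*M=\R^{N+1}\times S^N$ and $B=\supp L$. The set $B$ is compact, subanalytic and isotropic, so $\dim B\leq N$. Let $V$ be the space of polynomials on $\R^{N+1}$ of degree at most $2N+3$. For $g\in V$, the homogeneous Hamiltonian $h_g(\xi)=|\xi|\,g(\xi/|\xi|)$ generates a contact isotopy whose time-one map is the analytic map
\[
\phi_g(y,u)=(y+\nabla h_g(u),u),\qquad \nabla h_g(u)=g(u)u+\nabla g(u)-\langle\nabla g(u),u\rangle u.
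\]
By Hermite interpolation, the $1$-jets of $g$ at any $N+2$ distinct points can be prescribed. So for distinct $u_1,\dots,u_{N+2}\in S^N$, the linear map $g\mapsto(\nabla h_g(u_j))_j$ is onto $(\R^{N+1})^{N+2}$.

Consider the definable set $\Sigma\subset V\times B^{N+2}$ of tuples $(g,(y_j,u_j)_j)$ such that the $u_j$ are distinct and the points $y_j+\nabla h_g(u_j)$ all coincide. Its nonempty fibers over $B^{N+2}$ are affine subspaces of $V$ of codimension $(N+1)^2$. Therefore
\[
\dim\Sigma\leq N(N+2)+\dim V-(N+1)^2=\dim V-1,
\]
and we can pick $g$ outside the projection of $\Sigma$. Distinct points in a fiber of $\pi$ have distinct $u$-coordinates, so each fiber of $\pi$ meets $\phi_g(B)$ in at most $N+1$ points. Let $\Psi$ be the autoequivalence associated to $\phi_g$ by Fact \ref{fact:sheaves}\eqref{f:gks}. Then $(\phi_g(\hLa),\Psi w,\phi_{g*}L,\phi_{g*}\theta)$ is a sheaf model of dimension $n$. We may thus assume that $\pi|_B$ has finite fibers.

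\emph{Step 3: choosing the vertical direction.} The set $\pi(B)\subset\R^{N+1}$ is definable of dimension at most $N$. By the good directions lemma \cite[Ch.\ 7, Sec.\ 4]{vdD}, there is a direction such that every line in that direction meets $\pi(B)$ in a finite set. Take it as the last coordinate axis.
\end{proof}

For the rest of this section, we fix a model as in Proposition \ref{prop:generic} and put $e=N-n$. We also fix $R>0$ such that the open cube $O=(-R,R)^{N+1}$ contains $\pi(\supp L)$. Since $w:\mc C\to\Sh(M)$ preserves limits and colimits, it has a left adjoint $w^\ell:\Sh(M)\to\mc C$.

\subsection{Localizing the Thom class}

\begin{lemma}\label{lem:lift}
There exist a compact definable set $K\subset\R^N$ with $\dim K\leq n$, a bounded $\R$-constructible complex $S$ on $M$ supported in $K\times[-R,R]$, and a morphism $\epsilon:S\to k_M$, such that $\theta$ is the image of a class
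\[
\tilde\theta\in H^e(S^*M;L\otimes\pi^{-1}S)
\]
under the map induced by $\epsilon$.
\end{lemma}

\begin{proof}
Let $\varpi=p\circ\pi$. It is proper with finite fibers on $\supp L$. Hence the derived pushforward $\mc L=\varpi_*L$ is constructible and \emph{concentrated in degree zero}. It is supported in the interior of the cube $\square=[-R,R]^N$. Choose a finite definable triangulation $T$ of $\square$ such that $\mc L$ is constant on each open simplex.

For $\tau\in T$ with barycenter $b_\tau$, let $D(\tau)$ be the closed dual cell. This is the union of the closed simplices $[b_{\tau_0},\dots,b_{\tau_j}]$ of the barycentric subdivision with $\tau\leq\tau_0<\dots<\tau_j$. In particular, $\dim D(\tau)\leq N-\dim\tau$. We claim that
\begin{equation}\label{eq:acyclic}
\Gamma(D(\tau);\mc L)\simeq\mc L_{b_\tau}.
\end{equation}
Indeed, $D(\tau)$ is a cone with apex $b_\tau$, and each half-open ray $(b_\tau,x]$ of this cone lies in a single open simplex of $T$. A constant sheaf on a half-open interval has no compactly supported cohomology. Projecting to the base of the cone gives $\Gamma_c(D(\tau)\setminus b_\tau;\mc L)=0$, which proves \eqref{eq:acyclic}.

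The dual cells of the vertices form a closed cover of $\square$ with nerve $T$, and $D(\tau)$ is the intersection of the dual cells of the vertices of $\tau$. The \v{C}ech complex of this cover is a resolution \cite[Sec.\ 2.8]{KS}
\[
k_\square\xrightarrow{\ \sim\ }C^\bullet,\qquad C^j=\bigoplus_{\dim\tau=j}k_{D(\tau)}.
\]
The subcomplex $C^{\geq e}$ is supported on
\[
K=\bigcup_{\dim\tau\geq e}D(\tau),\qquad \dim K\leq N-e=n.
\]
The quotient $C^\bullet/C^{\geq e}$ is an iterated extension of the $C^j[-j]$ with $j<e$. By \eqref{eq:acyclic}, the hypercohomology of $\mc L\otimes(C^\bullet/C^{\geq e})$ vanishes in degrees $\geq e$. It follows that
\begin{equation}\label{eq:onto}
H^e(\R^N;\mc L\otimes C^{\geq e})\longrightarrow H^e(\R^N;\mc L)
\end{equation}
is surjective.

Now set $S=(p^{-1}C^{\geq e})_O$, and let $\epsilon$ be the composite $S\to(p^{-1}C^\bullet)_O\simeq k_O\to k_M$. Since $\pi(\supp L)\subset O$, we have $L\otimes\pi^{-1}S=L\otimes\varpi^{-1}C^{\geq e}$. By the projection formula, the map $H^e(S^*M;L\otimes\pi^{-1}S)\to H^e(S^*M;L)$ is \eqref{eq:onto}. So $\theta$ lifts.
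\end{proof}

Define a colimit-preserving endofunctor of $\mc C$ by
\[
\Phi(F)=w^\ell(wF\otimes S).
\]
The morphism $\epsilon$ and the counit $w^\ell w\to\id$ give a natural transformation $a:\Phi\to\id_{\mc C}$.

\begin{proposition}\label{prop:retract}
The transformation $a$ has a section. Thus $\id_{\mc C}$ is a summand of $\Phi$.
\end{proposition}

\begin{proof}
Consider the following composite $\beta$, which is natural in $F$ and $G$:
\begin{align*}
\hom_{\mc C}(\Phi F,G)&\simeq\hom(wF\otimes S,wG)\simeq\hom\big(S,\sHom(wF,wG)\big)\\
&\longrightarrow\hom\big(\pi^{-1}S,\muhom(wF,wG)\big)\\
&\longrightarrow\Gamma\big(S^*M;L\otimes\muhom(wF,wG)\big)[e].
\end{align*}
The first arrow is induced by \eqref{eq:mu}. The second tensors a morphism with $L$ and applies the result to $\tilde\theta$.

Let $a^*:\hom_{\mc C}(F,G)\to\hom_{\mc C}(\Phi F,G)$ be precomposition with $a$. The image of $a^*f$ in the second line is $\mu(wf)\circ\pi^{-1}\epsilon$. Since $\epsilon$ carries $\tilde\theta$ to $\theta$, by a homotopy which does not depend on $F$ or $G$, we get $\beta\circ a^*\simeq\Theta$. By Definition \ref{def:model}, $a^*$ therefore has a natural left inverse. By the Yoneda lemma, this left inverse is precomposition with a natural transformation $s:\id_{\mc C}\to\Phi$, and $a\circ s\simeq\id$.
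\end{proof}

\subsection{Counting cones}
By Fact \ref{fact:sheaves}\eqref{f:constr}, we may fix a subanalytic stratification $\mc S$ of $M$ for which every $wF$ is weakly constructible.

\begin{lemma}\label{lem:generators}
If $Z\subset M$ is bounded, definable and locally closed, then $w^\ell k_Z$ is compact. For each $y\in M$, the functor $F\mapsto(wF)_y$ is corepresented by a compact object $Q_y$.
\end{lemma}

\begin{proof}
Choose a locally finite subanalytic triangulation of $M$ compatible with $Z$ and $\mc S$. If $\sigma$ is an open simplex and $y\in\sigma$, then \cite[Prop.\ 8.1.4]{KS} gives
\[
\hom_{\mc C}(w^\ell k_{\operatorname{star}(\sigma)},F)\simeq\Gamma(\operatorname{star}(\sigma);wF)\simeq(wF)_y.
\]
The right hand side commutes with direct sums, so $Q_y=w^\ell k_{\operatorname{star}(\sigma)}$ is compact. The sheaf $k_{\operatorname{star}(\sigma)}$ is a finite iterated extension of the $k_{\sigma'}$ with $\sigma'\geq\sigma$. By descending induction on $\dim\sigma$, each $w^\ell k_\sigma$ is compact. Finally, $k_Z$ is a finite iterated extension of sheaves $k_\sigma$.
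\end{proof}

The complex $S$ is constructible with compact support. Hence there is a finite definable partition $\mc P$ of $K\times[-R,R]$, independent of $F$, for which all the complexes $wF\otimes S$ are weakly constructible.

\begin{lemma}\label{lem:layers}
There is a finite direct sum $P$ of sheaves $k_Z$, with $Z$ bounded, definable and locally closed, which has the following property. Every $E\in\Sh(M)$ which is supported in $K\times[-R,R]$ and weakly constructible for $\mc P$ lies in $\langle\ads(P)\rangle_{n+1}$.
\end{lemma}

\begin{proof}
Take a cylindrical cell decomposition of $\R^N\times\R$ compatible with $\mc P$ and with the hyperplanes $\R^N\times\{\pm R\}$. Then take a finite definable triangulation of $K$ compatible with the cells in $\R^N$. Over each open simplex $\sigma$ we obtain continuous definable functions
\[
-R=t_0<t_1<\dots<t_m=R
\]
such that each graph, and each band between consecutive graphs, lies in one part of $\mc P$. Let $P$ be the sum of the $k_Z$, where $\sigma$ runs over the simplices and $Z\subset\sigma\times[-R,R]$ runs over the unions of consecutive graphs and bands. There are finitely many such $Z$.

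Let $E$ be as in the statement, and fix $\sigma$. A fiberwise piecewise linear homeomorphism of $\sigma\times\R$ makes the functions $t_j$ constant. In these coordinates, $E|_{\sigma\times\R}$ is locally constant along each slice $\sigma\times\{t\}$. As $\sigma$ is an open simplex, it is the pullback of a complex on $\R$ \cite[Prop.\ 2.7.8]{KS}, to which Lemma \ref{lem:line} applies. Only intervals in $[-R,R]$ occur, because of the support condition. Pullback and extension by zero commute with direct sums, so $E_{\sigma\times\R}\in\langle\ads(P)\rangle_1$.

Let $K_d$ be the $d$-skeleton of $K$, so that $K_{-1}=\emptyset$ and $K_n=K$. The exact triangles
\[
\bigoplus_{\dim\sigma=d}E_{\sigma\times\R}\longrightarrow E_{K_d\times\R}\longrightarrow E_{K_{d-1}\times\R}\xrightarrow{[1]}
\]
show by induction that $E_{K_d\times\R}\in\langle\ads(P)\rangle_{d+1}$. For $d=n$, this is the claim.
\end{proof}

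\begin{proof}[Proof of Theorem \ref{thm:model}]
Let $G=w^\ell P$, with $P$ as in Lemma \ref{lem:layers}. It is compact by Lemma \ref{lem:generators}. The functor $w^\ell$ is exact and preserves direct sums. Applying Lemma \ref{lem:layers} to $wF\otimes S$, we find that $\Phi F\in\langle\ads(G)\rangle_{n+1}$ for every $F\in\mc C$. By Proposition \ref{prop:retract}, the same holds for $F$. If $F$ is compact, Lemma \ref{lem:compact} gives $F\in\langle G\rangle_{n+1}$. Thus $\rdim\mc C^c\leq n$.

The decomposition in Lemma \ref{lem:line} is not functorial, so for the diagonal dimension we use a different filtration. Take a finite definable triangulation of $K\times[-R,R]$ compatible with $\mc P$. It has dimension at most $n+1$. Its skeleta filter $wF\otimes S$, functorially in $F$, with graded pieces
\[
\bigoplus_{\dim\sigma=d}(wF\otimes S)_\sigma,\qquad 0\leq d\leq n+1.
\]
Pick a point $y_\sigma$ in each open simplex $\sigma$. Since $\sigma$ is contractible, there is a natural isomorphism $(wF\otimes S)_\sigma\simeq(wF)_{y_\sigma}\otimes S_{y_\sigma}\otimes k_\sigma$. Hence $\Phi$ has a filtration with the $n+2$ graded pieces
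\[
\bigoplus_{\dim\sigma=d}\hom(Q_{y_\sigma},-)\otimes S_{y_\sigma}\otimes w^\ell k_\sigma.
\]
The stalks $S_{y_\sigma}$ are finite dimensional. The objects $Q=\bigoplus_\sigma Q_{y_\sigma}$ and $Q'=\bigoplus_\sigma w^\ell k_\sigma$ are compact by Lemma \ref{lem:generators}. So $\Phi$ lies in $\langle\hom(Q,-)\otimes Q'\rangle_{n+2}$, and so does its summand $\id_{\mc C}$. Thus $\ddim\mc C^c\leq n+1$.
\end{proof}

\begin{corollary}\label{cor:tame}
If $(X,\fk f)$ is tame of dimension $2n$, then $\rdim\W(X,\fk f)\leq n$ and $\ddim\W(X,\fk f)\leq n+1$. In particular, Theorem \ref{thm:main} holds.
\end{corollary}

\begin{proof}
Combine Theorem \ref{thm:gps}\eqref{g:compare}, Proposition \ref{prop:model} and Theorem \ref{thm:model}.
\end{proof}

\begin{remark}\label{rem:limits}
The stable polarization is used in two ways. It is a hypothesis of the comparison \cite[Thm.\ 1.4]{GPS3} between Fukaya categories and microlocal sheaves. It also allows the skeleton to be thickened by disks, which is where the Thom class comes from. Our argument does not settle \eqref{eq:goal} without this hypothesis. We also do not know whether the bound $n+1$ on the diagonal dimension is attained.
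\end{remark}

\section{Applications to Orlov's conjecture}\label{sec:applications}

\begin{proof}[Proof of Theorem \ref{thm:orlov}]
Theorem \ref{thm:main} gives $\rdim D^b\Coh(Y)\leq n$. The opposite inequality holds for every reduced separated scheme of finite type and dimension $n$ over a field \cite[Prop.\ 7.16]{Ro}.
\end{proof}

By Corollary \ref{cor:tame}, the same proof works when the mirror is any tame stopped Weinstein manifold of dimension $2n$. In the examples below, $k=\C$.

\begin{example}[Products of log Calabi--Yau surfaces and toric varieties]
A product of tame stopped manifolds is tame, since its relative skeleton is the product of the relative skeleta. By the K\"unneth and generation theorems of \cite[Sec.\ 1]{GPS2}, its wrapped Fukaya category is Morita equivalent to the tensor product of those of the factors. The same is true of $D^b\Coh$ for a product of smooth varieties \cite{To}. So the class of smooth varieties having a tame mirror of the same complex dimension is closed under products, and Conjecture \ref{conj:orlov} holds for all its members.

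As explained in \cite[Sec.\ 4.4]{BC}, this class contains the smooth toric varieties and the rational surfaces $Y_{p,q,r}$ studied by Keating \cite{Ke}. Hence Conjecture \ref{conj:orlov} holds for
\[
Y_{p_1,q_1,r_1}\times\dots\times Y_{p_s,q_s,r_s}\times\mathbf T,
\]
for any $s\geq0$ and any smooth quasi-projective toric variety $\mathbf T$. This does not follow formally from the conjecture for the factors, because the Rouquier dimension is not subadditive under tensor products; see \cite{El}.
\end{example}

\begin{example}[Toric boundary divisors]
Let $\mathbf T$ be a smooth toric variety to which the mirror theorem of Gammage and Shende \cite[Thm.\ 1.0.1]{GS1} applies, and let $\partial\mathbf T$ be its toric boundary. The mirror of $\partial\mathbf T$ is a hypersurface in $(\C^*)^{\dim \mathbf T}$, with its natural stable polarization. Theorem \ref{thm:orlov} gives
\[
\rdim D^b\Coh(\partial\mathbf T)=\dim\partial\mathbf T
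\]
in every dimension. The case $\dim\partial\mathbf T\leq3$ is in \cite[Sec.\ 4.4]{BC}.
\end{example}

\begin{example}[Large complex structure limits]
More generally, Gammage and Shende \cite{GS2} consider unions of toric varieties glued along toric strata according to a \emph{fanifold}. To a fanifold of dimension $n$ they associate a polarized stopped Weinstein manifold of dimension $2n$ with subanalytic skeleton, and they prove mirror symmetry in this setting. Whenever their theorem applies and the glued space $Y$ is a reduced separated scheme of finite type and dimension $n$, we conclude that $\rdim D^b\Coh(Y)=n$.
\end{example}

\end{document}
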